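\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Local existence and generic non-existence for the Lorentzian Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth metric of indefinite signature, in dimension at least three, is near each point the initial value of a Ricci flow of any prescribed finite regularity, although the equation is backward parabolic in an open cone of directions. On closed manifolds, short-time existence is false: we exhibit open sets of Lorentzian metrics in which flows are unique and the generic smooth metric has no flow.
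\end{abstract}

\section{Introduction}

This paper is concerned with the initial value problem for the Ricci flow
\begin{equation}\label{RF}
\partial_t g=-2\Ric(g),\qquad g|_{t=0}=g_0,
\end{equation}
when the smooth metric $g_0$ is Lorentzian or, more generally, indefinite. The parameter $t$ is not a coordinate on the manifold. There are two basic existence questions:
\begin{itemize}
\item does \eqref{RF} have a solution for a short time near a given point?
\item does it have a solution for a short time on the whole manifold, if the manifold is closed?
\end{itemize}
\emph{In dimension $n\ge3$, we show that the answer to the first question is always yes, and that the answer to the second one is in general no.}

\bigskip

For closed Riemannian manifolds, short-time existence and uniqueness are due to Hamilton \cite{Ham}, and DeTurck \cite{DeT} reduced the problem to a parabolic system. The flow is also the one-loop renormalization group equation of the nonlinear sigma model \cite{Fri}, which is one reason to consider Lorentzian metrics. DeTurck's reduction makes sense in any signature and gives a system with principal part $\partial_t-g^{ab}\partial_a\partial_b$. A mode of frequency $\xi$ then grows at the rate $-g^{ab}\xi_a\xi_b$, which is unbounded on the timelike cone. For linear equations, such growth is the classical obstruction to solvability for smooth data \cite{Lax,Miz}. For nonlinear first-order systems, M\'etivier \cite{Met05} showed that it rules out H\"older dependence on the data. Instability of this kind does not by itself decide whether solutions exist.

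The existence results for \eqref{RF} in Lorentzian signature that we know of rely on a special structure. They concern homogeneous metrics and solitons \cite{Ond,BCGG}, or static metrics, for which the timelike direction drops out and a parabolic system remains (compare \cite{Lis}). We know of no earlier existence theorem for general smooth data, and of no non-existence theorem which allows solutions without symmetry.

\subsection{Local existence}

\begin{theorem}[Local existence in indefinite signature]\label{t-local}
Let $g_0$ be a smooth metric of indefinite signature on a manifold $\cM$ of dimension $n\ge3$. For every $x_0\in\cM$ and every integer $m\ge2$, there are a neighborhood $\Omega$ of $x_0$, a time $T>0$, and a solution $g\in C^m([0,T]\times\Omega)$ of \eqref{RF}.
\end{theorem}

No analyticity, symmetry or curvature condition is assumed. Applied to $-g_0$, the theorem also gives a flow backward in time. Both $\Omega$ and $T$ depend on $m$, and we do not claim that the flow can be taken $C^\infty$.

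The mechanism is nonlinear. Small high-frequency waves are sent through $\Omega$ along null geodesics, during very short intervals of $t$. Each beam acts on the metric as a source, and so amplifies or damps any beam which crosses it. This effect is of order four in the amplitude. We show that it can imitate an arbitrary small source, and we use it to cancel the errors which the linear theory leaves behind.

Several ingredients have precedents. The quadratic effect of high-frequency waves on the Ricci tensor is the backreaction studied by Burnett \cite{Bur} and Huneau--Luk \cite{HL}. M\'etivier \cite{Met93} used nonlinear interactions of oscillations in his counterexamples to Holmgren uniqueness. Interactions of four waves serve as artificial sources in the work of Kurylev--Lassas--Uhlmann \cite{KLU}, and rapid switching is used to reach new directions in control theory \cite{AS}.

\subsection{Closed Lorentzian manifolds}

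Let $(\Sigma,g_\Sigma)$ be a closed Riemannian manifold with negative Ricci curvature. One may take a hyperbolic surface or, by Lohkamp's theorem \cite{Loh}, a suitable metric on any closed manifold of dimension at least three. Set
\[
\cM=(\R/2\pi\mathbb Z)\times\Sigma,\qquad g_*=-dz^2+g_\Sigma .
\]

\begin{theorem}[Generic non-existence and uniqueness]\label{t-closed}
There is a $C^2$-open neighborhood $\cU$ of $g_*$ with the following properties.
\begin{enumerate}
\item For all $g_0$ in a dense $G_\delta$ subset of $\cU\cap C^\infty$, with the $C^\infty$ topology, there is no $T>0$ for which \eqref{RF} has a solution in $C^5([0,T]\times\cM)$.
\item Two $C^5$ solutions with the same initial value in $\cU$ coincide for a short time.
\end{enumerate}
\end{theorem}

In particular, the local flows of Theorem \ref{t-local} cannot in general be patched together. The proof applies the logarithmic convexity method of Agmon--Nirenberg \cite{AN} to the system introduced by Kotschwar \cite{Kot} for backward uniqueness of the Riemannian flow. There is no ellipticity here, and the coercivity comes instead from the sign of the Ricci tensor on the null cone. We do not know what happens on closed manifolds when this sign is reversed.

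\bigskip

Section \ref{s-abstract} reduces local solvability to the approximate production of small sources. Theorems \ref{t-local} and \ref{t-closed} are proved in Sections \ref{s-local} and \ref{s-closed}.

\section{An abstract framework for local solvability}\label{s-abstract}

We consider, for $g=g(t,x)\in\R^d$ close to a constant $\eta$, and $x\in\R^n$, the operator
\begin{equation}\label{P}
P(g)=\partial_tg-G^{ab}(g)\partial_a\partial_bg-Q(g,\partial_xg).
\end{equation}
The $G^{ab}=G^{ba}$ are smooth real scalar functions, with no sign condition, and $Q$ is smooth and quadratic in $\partial_xg$. We fix an integer $s\ge2n+8$. We write $\|\cdot\|_r$ for the norm of $H^r(\R^{1+n})$, and $B_\rho=\{|x|<\rho\}$. The letter $\tau$ always denotes a negative power of $2$, and $I_\tau=[\tau,2\tau]$. Our assumptions are as follows.

\begin{enumerate}
\item[\bf (H.1)] (\emph{Formal solution}) There is a smooth $\bar g$ such that $\bar g-\eta$ is supported in $[-1,1]\times\overline{B_1}$, $\|\bar g-\eta\|_{C^{s+2}}\le\varepsilon$, and $P(\bar g)$ vanishes to infinite order at $t=0$.

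\item[\bf (H.2)] (\emph{Production of small sources}) For every integer $\kappa\ge1$ there is $C_1$ such that, for all large $p$ and all $C_0$, the following holds with some $\tau_0,C>0$. To each $F\in C^{n+4}((0,2\tau_0]\times\R^n)$, supported in $|x|\le3/2$ and satisfying
\begin{equation}\label{F}
|\partial_{t,x}^\beta F|\le C_0t^p,\qquad|\beta|\le n+4,
\end{equation}
one can associate $U\in C^\infty((0,2\tau_0]\times B_2)$ such that on $I_\tau\times B_2$, for $\tau\le\tau_0$,
\begin{equation}\label{H2}
\|U\|_{C^{s+1}}\le C\tau^{p/5},\qquad\|P(\bar g+U)\|_{C^{s-1}}\le C\tau^{p-C_1},\qquad\|P(\bar g+U)-F\|_{L^2}\le C\tau^{p+\kappa}.
\end{equation}
The map $F\mapsto U$ is continuous from $C^{n+4}_{\rm loc}$ to $C^{s+1}_{\rm loc}$.
\end{enumerate}

In {\bf (H.2)}, the gain $\tau^\kappa$ is required only in $L^2$, and a loss $\tau^{-C_1}$ is allowed in high norms. It is essential that $C_1$ does not depend on $p$.

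\begin{theorem}\label{t-abstract}
Assume {\bf (H.1)}--{\bf (H.2)}, with $\varepsilon$ small enough depending on $P$ and $s$. Then there are $T>0$ and $g\in\eta+H^s(\R^{1+n})$ such that $g=\bar g$ for $t\le0$, and $P(g)=0$ on $(0,T)\times B_1$.
\end{theorem}

The linearization of $P$ at $\bar g$ is $L=\partial_t-G^{ab}(\bar g)\partial_a\partial_b+M^a\partial_a+M$, where the matrices $M^a,M$ are compactly supported and $O(\varepsilon)$ in $C^s$. For $\|g-\bar g\|_s\le\varepsilon$, we set
\[
L_g=\partial_t-G^{ab}(g)\partial_a\partial_b+M^a\partial_a+M.
\]
The linear input is the next lemma. It solves $L_gv=f$ locally in time, up to a smoother remainder.

\begin{lemma}\label{l-linear}
There are $C_*,C$, independent of $\tau$ and $g$, and linear operators $W_\tau,R_\tau$ with the following properties. If $f$ is supported in $\tau/2\le t\le2\tau$, then $W_\tau f$ and $R_\tau f$ are supported in $[\tau/4,4\tau]\times\overline{B_{3/2}}$, and
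\begin{gather*}
L_gW_\tau f=f-R_\tau f\quad\text{on }\R\times B_1,\\
\|W_\tau f\|_s\le C\tau^{-C_*}\|f\|_{s-1},\qquad\|R_\tau f\|_s\le C\tau^{-C_*}\|f\|_0.
\end{gather*}
As maps of $(g,f)$, both are weakly sequentially continuous from $H^s\times H^{s-1}$ to $H^s$.
\end{lemma}

\begin{proof}
Let $r$ be an integer in $[0,s-1]$, let $\Xi=(\xi_t,\xi)$ be dual to $(t,x)$, and put $\mathcal G=-\partial_aG^{ab}(g)\partial_b$. Recall that $H^{r_1}\cdot H^{r_2}\subset L^2$ if $r_1,r_2\ge0$ and $r_1+r_2>(n+1)/2$. For $|\beta|\le r$ and a symbol $\pi(\Xi)$ of order zero,
\begin{equation}\label{comm}
\|[\mathcal G,\partial^\beta]v\|_0+\|[\mathcal G,\pi(D)]v\|_r\le C\varepsilon\|v\|_{r+1},\qquad\|[\langle D\rangle,G^{ab}(g)]v\|_0\le C\varepsilon\|v\|_0.
\end{equation}
The first bound follows from the product rule. For the second, apply the mean value theorem to $\pi(\Xi)-\pi(\Xi')$ where $|\Xi-\Xi'|\le\langle\Xi'\rangle/2$, and the product rule elsewhere. The third follows from Young's inequality, since $\langle\Xi\rangle$ is Lipschitz.

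\medskip
\emph{Step 1: model operators.} Let $A=\mathcal G+ih(D)$, with $h$ real and $c\langle\Xi\rangle\le\pm h\le C\langle\Xi\rangle$. As $\mathcal G$ is symmetric, $A$ is injective on $H^1$. By \eqref{comm},
\[
\pm\mathrm{Im}\,(Aw,\langle D\rangle w)_{L^2}\ge(c-C\varepsilon)\|w\|_1^2,\qquad w\in H^2.
\]
Taking $w=\partial^\beta v$ gives $\|v\|_{r+1}\le C\|Av\|_r$ for $v\in H^{r+2}$. The same bound holds, uniformly in $\epsilon'>0$, for $A\pm i\epsilon'\langle D\rangle^2$. This operator is invertible from $H^{r+2}$ to $H^r$, by the Lax--Milgram lemma and difference quotients. Letting $\epsilon'\to0$, we obtain a bounded inverse $A^{-1}:H^r\to H^{r+1}$, which does not depend on $r$.

\medskip
\emph{Step 2: a parametrix.} For $\gamma\in\R^n$, let $h_\gamma(\Xi)=\xi_t-2G^{ab}(\eta)\gamma_a\xi_b$. Then
\begin{equation}\label{weight}
e^{-\gamma\cdot x}L_ge^{\gamma\cdot x}=\mathcal G+ih_\gamma(D)+M_\gamma^a\partial_a+M_\gamma,
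\end{equation}
where $M^a_\gamma=O(\varepsilon)$ in $H^{s-1}$, and $M_\gamma$ is a constant plus a bounded element of $H^s$.

We use here that the matrix $G^{ab}(\eta)$ is invertible. \emph{This is a standing assumption on \eqref{P}}, and it holds for the Ricci flow. It implies that at each $\Xi\ne0$ some $h_\gamma$ is non-zero. Hence there are finitely many $\gamma_j$ and real symbols $\pi_j$ of order zero such that $\sum\pi_j^2=1$ for $|\Xi|\ge1$, and $\pm h_{\gamma_j}\ge c\langle\Xi\rangle$ on the support of $\pi_j$. Choose $A_j$ as in Step 1 with $h=h_{\gamma_j}$ on that support. Fix $\zeta\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_1$, and put
\[
E_0=\sum_j\zeta e^{\gamma_j\cdot x}\pi_j(D)A_j^{-1}\pi_j(D)e^{-\gamma_j\cdot x}\zeta.
\]
We have $(\mathcal G+ih_{\gamma_j})\pi_jA_j^{-1}=\pi_j+[\mathcal G,\pi_j]A_j^{-1}$, and $\sum\zeta e^{\gamma_j\cdot x}\pi_j^2e^{-\gamma_j\cdot x}\zeta-\zeta^2$ is of order $-1$. By \eqref{comm} and \eqref{weight}, it follows that $L_gE_0f=f+K_0f+K_1f$ on $\R\times B_1$, where $K_0$ has norm $O(\varepsilon)$ on $H^r$ and $K_1:H^r\to H^{r+1}$ is bounded. The operators $E=E_0(1+K_0)^{-1}$ and $K=K_1(1+K_0)^{-1}$ both map $H^r$ to $H^{r+1}$, and
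\[
L_gEf=f+Kf\quad\text{on }\R\times B_1.
\]
Taking real parts, we may assume that they are real.

\medskip
\emph{Step 3: localization in time.} Take $\theta_0,\dots,\theta_{s-1}\in C_c^\infty(\tau/4,4\tau)$, rescaled from fixed functions, with $\theta_0=1$ on $[\tau/2,2\tau]$ and $\theta_{r+1}=1$ on the support of $\theta_r$. Define
\[
f_0=f,\qquad f_{r+1}=-\zeta(\theta_rKf_r+\theta_r'Ef_r),\qquad W_\tau f=\zeta\sum_{r<s}\theta_rEf_r,\qquad R_\tau f=f_s.
\]
On $\R\times B_1$ we have $L_g(\theta_rEf_r)=f_r-f_{r+1}$. Each step gains one derivative and costs a fixed power of $\tau$. This proves the identity and the bounds.

Finally, $A_j^{-1}f$ is weakly sequentially continuous in $(g,f)$, by the uniform bounds and the injectivity of $A_j$. This property passes to compositions and to the uniformly convergent Neumann series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-abstract}]
Take an integer $\kappa\ge C_*+1$, let $C_1$ be given by {\bf (H.2)}, and put $C_2=C_1+C_*+s+1$. We next choose $p$ large, and last a small dyadic $T$. Constants may depend on $p$, but not on $T$.

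Let $\mathcal X$ be the set of families $(v_\tau,F_\tau)_{\tau\le T}$, supported in $[\tau/4,4\tau]\times\overline{B_{3/2}}$, such that
\[
\|v_\tau\|_s\le\tau^{p-C_2},\qquad\|F_\tau\|_s\le\tau^p.
\]
With the product of the weak topologies, $\mathcal X$ is convex, compact and metrizable. Given an element of $\mathcal X$, put $v=\sum v_\tau$ and $F=\sum F_\tau$. By Sobolev embedding, $F$ satisfies \eqref{F}. Let $U$ be given by {\bf (H.2)}. We extend it by zero for $t\le0$, and cut it off for $t\ge4T$ and near $|x|=2$, without changing it on $(0,2T]\times B_{3/2}$. Then $g=\bar g+U+v$ satisfies $\|g-\bar g\|_s\le\varepsilon$.

Define $\mathcal N$ by
\[
P(g)=P(\bar g+U)+L_gv+\mathcal N.
\]
It contains no second derivatives of $v$. By Taylor's formula, each of its terms has a factor $v$ or $\partial_xv$, and a further factor among $v,\partial_xv,U,\partial_xU,\partial_x^2U$.

Let $(\phi_\tau)$ be a dyadic partition of unity in $t$, with $\phi_\tau$ supported in $[\tau/2,2\tau]$. Since $H^{s-1}$ is an algebra, for large $p$ we have
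\[
\|\phi_\tau\zeta\mathcal N\|_{s-1}\le C\tau^{-2s-1}(\tau^{p/5}+\tau^{p-C_2})\tau^{p-C_2}\le C\tau^{p+\kappa}.
\]
Thus $f_\tau=\phi_\tau\zeta\,(P(\bar g+U)-F+\mathcal N)$ satisfies $\|f_\tau\|_0\le C\tau^{p+\kappa}$ and $\|f_\tau\|_{s-1}\le C\tau^{p-C_1-s}$. By Lemma \ref{l-linear},
\[
\|W_\tau f_\tau\|_s\le C\tau\cdot\tau^{p-C_2},\qquad\|R_\tau f_\tau\|_s\le C\tau\cdot\tau^p.
\]
For small $T$, the map $(v_\tau,F_\tau)\mapsto(-W_\tau f_\tau,-R_\tau f_\tau)$ therefore sends $\mathcal X$ to itself. It is continuous, by {\bf (H.2)}, Lemma \ref{l-linear} and Rellich's theorem. The Schauder--Tychonoff theorem gives a fixed point. At this point, on $(0,T)\times B_1$,
\[
P(g)=F+\sum f_\tau+L_gv=F+\sum R_\tau f_\tau=0.\qedhere
\]
\end{proof}

\section{Local existence for the Ricci flow}\label{s-local}

We now prove Theorem \ref{t-local}. In coordinates, let $V^c=g^{ab}\Gamma^c_{ab}$ and $P(g)=\partial_tg+2\Ric(g)-\mathcal L_Vg$. This operator has the form \eqref{P}, with $d=n(n+1)/2$, $G^{ab}=g^{ab}$ and
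\begin{equation}\label{Shi}
Q_{ij}=\tfrac12g^{ab}g^{ce}\big(\partial_ig_{ca}\partial_jg_{eb}+2\partial_ag_{jc}\partial_eg_{ib}-2\partial_ag_{jc}\partial_bg_{ie}-2\partial_jg_{ca}\partial_bg_{ie}-2\partial_ig_{ca}\partial_bg_{je}\big).
\end{equation}
See \cite[Lemma 2.1]{Shi}; the identity is algebraic and holds in every signature. If $g\in C^{m+2}$ solves $P(g)=0$, its pull-back by the flow of $-V$ is a $C^m$ Ricci flow on a smaller set, with the same initial value. We choose $s$ so that $H^s\subset C^{m+2}$.

Take coordinates $x^0,\dots,x^{n-1}$ centered at $x_0$, in which $\eta=g_0(x_0)$ is diagonal and its first three entries are $\pm(-1,1,1)$. By parabolic scaling, we may replace the components $g_0(x)$ by $g_0(\rho x)$, with $\rho$ small. We then interpolate with $\eta$ in $B_1\setminus B_{1/2}$. The resulting datum tends to $\eta$ in $C^\infty$ as $\rho\to0$. The equation determines a formal power series in $t$, whose higher coefficients are supported in $\overline{B_1}$ and tend to zero. Borel's lemma gives $\bar g$ satisfying {\bf (H.1)}, with $\varepsilon$ as small as we wish. It remains to check {\bf (H.2)}.

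\subsection{Null directions and the quadratic symbol}

Indices are now raised with $\bar g$. Taylor's formula gives, in $C^{s-1}$,
\begin{equation}\label{Taylor}
P(\bar g+u)=P(\bar g)+Lu-Q_2(u,u)-Q_3(u,u,u)-Q_4(u,u,u,u)+O(\|u\|^5_{C^{s+1}}).
\end{equation}
The $Q_j$ are symmetric multilinear operators with smooth coefficients. Each of their terms contains at most two $x$-derivatives in total. The only term of $Q_2(u,u)$ with a second derivative is $-u^{ab}\partial_a\partial_bu$.

Write $\xi\odot\xi'=\xi\otimes\xi'+\xi'\otimes\xi$. If $\xi=d_x\varphi$ is null and $A$ is a real symmetric tensor, then by \eqref{Shi} the coefficient of $\lambda^2$ in $Q_2(e^{i\lambda\varphi}A,e^{-i\lambda\varphi}A)$ is
\[
q(\xi,A)=A(\xi,\xi)A+\tfrac12\mathrm{tr}(A^2)\,\xi\otimes\xi+A\xi\otimes A\xi-\xi\odot A^2\xi.
\]

\begin{lemma}\label{l-span}
For each null $\xi\ne0$, the tensors $q(\xi,A)$ span the space of symmetric tensors.
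\end{lemma}

\begin{proof}
Choose a null $\xi'$ with $\langle\xi,\xi'\rangle=1$. The orthogonal complement of $\xi,\xi'$ is nondegenerate, and it is non-trivial since $n\ge3$. For $a\in\R$, a covector $e$ and a symmetric tensor $B$ in that complement, and $A=a\,\xi'\otimes\xi'+\xi'\odot e+B$, we compute
\[
q(\xi,A)=2a^2\xi'\otimes\xi'+2a\,\xi'\odot e+aB+\big(e\otimes e-\langle e,e\rangle\,\xi\odot\xi'\big)-\xi\odot Be+\tfrac12\mathrm{tr}(B^2)\,\xi\otimes\xi.
\]
The six terms have different homogeneities in $(a,e,B)$, so each lies in the span. Together they generate all symmetric tensors.
\end{proof}

We work in the slab $|x^0|\le2$, with $t\in[0,1]$ as a parameter. For $j=0,1,2$, let
\[
\xi_j=dx^0+\cos(2\pi j/3)\,dx^1+\sin(2\pi j/3)\,dx^2.
\]
These covectors are null and pairwise non-orthogonal for $\eta$. Let $\varphi_j$ solve $\bar g^{ab}\partial_a\varphi_j\partial_b\varphi_j=0$, with $\varphi_j=\xi_j\cdot x$ near $x^0=-2$. For small $\varepsilon$, the method of characteristics gives a smooth solution in the slab, which is $C^2$-close to $\xi_j\cdot x$. Set
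\[
N_j=\bar g^{ab}\partial_a\varphi_j\partial_b,\qquad\cT_\varphi=2\bar g^{ab}\partial_a\varphi\,\partial_b+\bar g^{ab}\partial_a\partial_b\varphi-\partial_t\varphi-M^a\partial_a\varphi.
\]
The inverses $N_j^{-1}$ and $\cT_{\varphi_j}^{-1}$ are defined by integration along the rays of $N_j$, with zero data on $x^0=-2$.

A solution of $\cT_{\varphi_j}A=0$ with constant real data is real and stays $O(\varepsilon)$-close to its data. By Lemma \ref{l-span}, there are solutions $A_1,\dots,A_d$ of $\cT_{\varphi_0}A=0$ such that the tensors $q_\nu=q(d_x\varphi_0,A_\nu)$ form a basis at each point. For $j=1,2$, taking $a=e=0$ in the proof of that lemma, we find a solution $\tilde A_j$ of $\cT_{\varphi_j}A=0$ such that $\tilde q_j=q(d_x\varphi_j,\tilde A_j)$ is close to $\frac12\xi_j\otimes\xi_j$. In particular, $c_j=\tilde q_j(N_0,N_0)$ is bounded away from zero.

The interaction of two beams will be described by the following operators, acting on tensor fields $Z=\sum Z_\nu q_\nu$:
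\begin{equation}\label{K}
\cK_jZ=\sum_\nu q_\nu N_0^{-2}(c_jZ_\nu)+\tilde q_jN_j^{-2}\big(Z(N_j,N_j)\big),\qquad j=1,2.
\end{equation}

\begin{lemma}\label{l-K}
Every $F$ supported in $|x|\le3/2$ can be written $F=\cK_1Z^1+\cK_2Z^2$, where $Z^1,Z^2$ are obtained from $F$ by fixed differential operators of order two.
\end{lemma}

\begin{proof}
For $F=\sum F_\nu q_\nu$, put
\[
\hat F=\sum_\nu(N_0^2F_\nu)q_\nu,\qquad c_2Z^2=\hat F(N_1,N_1)\frac{d_x\varphi_2\otimes d_x\varphi_2}{(N_1\varphi_2)^2},\qquad c_1Z^1=\hat F-c_2Z^2.
\]
Then $Z^j(N_j,N_j)=0$, so the last term in \eqref{K} vanishes. The other terms add up to $F$, because $F$ vanishes near $x^0=-2$.
\end{proof}

Finally, let $y'\in\R^{n-1}$ solve $N_0y'=0$, with $y'=(x^1,\dots,x^{n-1})$ on $x^0=-2$. For $j=1,2$, the map $x\mapsto(\varphi_j,y')$ is $C^1$-close to an affine isomorphism. Hence $y_j=(\varphi_j,y')/R$ is a coordinate system on the slab. We fix $R$ so large that $y_j\in(-1,1)^n$ on all rays of $N_0,N_1,N_2$ which meet $B_2$. For $k\in\mathbb Z^n$, there is a splitting
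\begin{equation}\label{split}
k\cdot y_j=\psi_0+\psi_j,\qquad N_0\psi_0=0,\quad N_j\psi_j=0,
\end{equation}
in which $\psi_j$ is the term proportional to $\varphi_j$.

\subsection{Oscillatory solutions of the linearized equation}

Fix $\kappa$, and let $p$ be large. On $I_\tau$ we use the parameters
\begin{equation}\label{param}
\mu=\tau^{-\kappa},\quad J=8d(2\mu+1)^n,\quad\omega=J\mu^{n+3}/\tau,\quad\sigma=\omega^4,\quad\lambda=\omega^6,\quad\delta^4\lambda^4=J\tau^{p-1}.
\end{equation}
Only the amplitude $\delta$ depends on $p$, and $\delta\le\tau^{p/4}$.

We divide $I_\tau$ into $\mu^{n+3}$ equal \emph{cells}, and each cell into $J$ \emph{slots} of length $1/\omega$. The slots of a cell are labelled by the triples
\[
(j,\nu,k),\qquad j\in\{1,2\},\quad1\le\nu\le d,\quad k\in\mathbb Z^n,\quad|k|_\infty\le\mu,
\]
each triple being used four times. To each slot $S$ we attach a real number $\vartheta_S$, to be chosen later, and a real cutoff $\chi_S\in C_c^\infty(S)$, rescaled from a fixed function, with $\int\chi_S^4=|S|$. In the slot $S$ we use the four phases
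\[
\Phi_1=\lambda\varphi_0+\sigma t+\psi_0,\qquad\Phi_2=-\lambda\varphi_0,\qquad\Phi_3=\lambda\varphi_j-\sigma t+\psi_j+\vartheta_S,\qquad\Phi_4=-\lambda\varphi_j.
\]
Their sum is $k\cdot y_j+\vartheta_S$. For $\alpha\in\mathbb Z^4$, let $e_\alpha=e^{i\alpha\cdot\Phi}$. If $\alpha$ is not a multiple of $\mathbf1=(1,1,1,1)$, it belongs to one of three types, to which we assign a factor $\ell_\alpha$:
\begin{itemize}
\item[(a)] $\alpha_1\ne\alpha_2$ and $\alpha_3\ne\alpha_4$; then $\ell_\alpha=\lambda^{-2}$;
\item[(b)] exactly one of $\alpha_1-\alpha_2$ and $\alpha_3-\alpha_4$ is non-zero; then $\ell_\alpha=\lambda^{-1}$;
\item[(c)] $\alpha_1=\alpha_2\ne\alpha_3=\alpha_4$; then $\ell_\alpha=\sigma^{-1}$.
\end{itemize}
We call $\alpha$ \emph{pure} if $\alpha_1=\alpha_2=0$ or $\alpha_3=\alpha_4=0$. Only indices with $\sum|\alpha_l|\le4$ will occur.

For $h$ comparable to a power of $\tau$, we define two classes of amplitudes by the following bounds, for all $l$ and $\beta$:
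\[
b\in\cS(h):\quad|\partial_t^l\partial_x^\beta b|\le C_{l\beta}\,h\,\omega^{l+|\beta|},\qquad\qquad b\in\cS_0(h):\quad|\partial_t^l\partial_x^\beta b|\le C_{l\beta}\,h\,\omega^l.
\]
The constants must be independent of $\tau$, of the slot, and of the $\vartheta_S$. A finite sum of terms in the classes $e_\alpha\cS(\tau^{2p})$ is called \emph{negligible}.

\begin{lemma}\label{l-WKB}
\emph{(i)} Let $\alpha$ be of type \emph{(a)}, \emph{(b)} or \emph{(c)}, and let $b\in\cS(h)$ be supported in a slot. There is $b'\in\cS(\ell_\alpha h)$, with time support contained in that of $b$, such that $L(e_\alpha b')-e_\alpha b$ is negligible. In type \emph{(c)},
\[
i(\alpha_1-\alpha_3)\sigma b'-b\in\cS(\omega^{-2}h).
\]
If $b\in\cS_0(h)$, then $b'\in\cS_0(\ell_\alpha h)$, except possibly when $\alpha$ is of type \emph{(b)} and not pure.

\emph{(ii)} Let $b$ be smooth for $0<t\le2\tau_0$, with $b\in\cS_0(h)$ and $h$ comparable to a positive power of $\tau$. There is a smooth $b'\in\cS_0(h)$ such that $Lb'-b$ is negligible.
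\end{lemma}

\begin{proof}
(i) Write $\alpha\cdot\Phi=\lambda\varphi+(\alpha_1-\alpha_3)\sigma t+\psi$, where $\varphi=(\alpha_1-\alpha_2)\varphi_0+(\alpha_3-\alpha_4)\varphi_j$. All derivatives of $\psi$ are $O(\mu)$, and
\begin{equation}\label{conj}
e_{-\alpha}Le_\alpha=\lambda^2\langle d_x\varphi,d_x\varphi\rangle-i\lambda e^{-i\psi}\cT_\varphi e^{i\psi}+i(\alpha_1-\alpha_3)\sigma+e^{-i\psi}Le^{i\psi}.
\end{equation}
On either class of amplitudes, the four terms multiply the size by at most $\lambda^2$, $\lambda\omega$, $\sigma$ and $\omega^2$.

In type (a), we invert the first term; this is possible since $\langle d_x\varphi_0,d_x\varphi_j\rangle\ne0$. In type (b), the first term vanishes, and we invert the second by integration along the rays. This preserves $\cS$. If $\alpha$ is pure, then $e^{i\psi}$ commutes with $\cT_\varphi$ by \eqref{split}, so $\cS_0$ is preserved as well. In type (c), the first two terms vanish, and we invert the third. In each case the remaining terms leave an error of size $\omega^{-2}h$, in the same class. We repeat this finitely many times.

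(ii) The function $b_1=\int_0^tb$ belongs to $\cS_0(\tau h)$, since $\omega\ge1/\tau$. So does $Lb_1-b=(L-\partial_t)b_1$, because $x$-derivatives cost nothing in $\cS_0$. We again iterate.
\end{proof}

Part (ii) would fail in the class $\cS$. This is why we keep track of $\cS_0$ below.

\subsection{Interaction of four waves}

For a slot $S$ with label $(j,\nu,k)$, define
\begin{equation}\label{Y}
Y_S=-4\delta^4\lambda^4\,\cK_j\big(\cos(k\cdot y_j+\vartheta_S)\,q_\nu\big).
\end{equation}

\begin{proposition}\label{p-waves}
There is $C_3$, independent of $p$, with the following property. For large $p$ and any choice of the $\vartheta_S$, there are smooth real $u_1,\dots,u_4$, depending continuously on the $\vartheta_S$, such that on $I_\tau\times B_2$
\[
\|u_l\|_{C^{s+1}}\le C\delta^l\tau^{-C_3},
\]
and $u=u_1+\dots+u_4$ satisfies
\[
\|P(\bar g+u)\|_{C^{s-1}}\le C\tau^{p-C_3},\qquad\Big|P(\bar g+u)-\sum_S\chi_S^4Y_S\Big|\le C\tau^{p+\kappa}.
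\]
\end{proposition}

\begin{proof}
In view of \eqref{Taylor}, we consider the equations
\begin{equation}\label{hier}
\begin{aligned}
Lu_1&=0,\qquad Lu_2=Q_2(u_1,u_1),\qquad Lu_3=2Q_2(u_1,u_2)+Q_3(u_1,u_1,u_1),\\
Lu_4&=2Q_2(u_1,u_3)+Q_2(u_2,u_2)+3Q_3(u_1,u_1,u_2)+Q_4(u_1,u_1,u_1,u_1).
\end{aligned}
\end{equation}
We solve them up to negligible errors, except for the terms of index $\pm\mathbf1$ in the last one. In each slot, $u_l$ is a sum of components $u_l^\alpha\in e_\alpha\cS$, with $u_l^{-\alpha}=\overline{u_l^\alpha}$. Components with $\alpha\ne0$ are supported in the slots, so those of different slots do not interact. Components with $\alpha=0$ are defined globally in time by Lemma \ref{l-WKB}(ii). No amplitude depends on the $\vartheta_S$, which enter only through the factors $e_\alpha$.

\medskip
\noindent$\bullet$ \emph{First order.} Let $A^1=A^2=A_\nu$ and $A^3=A^4=\tilde A_j$. By \eqref{conj} and the transport equations, $L(e^{i\Phi_l}\delta\chi_SA^l)\in e^{i\Phi_l}\cS_0(\delta\sigma)$. Lemma \ref{l-WKB} gives
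\[
w_l\in e^{i\Phi_l}\big(\delta\chi_SA^l+\cS_0(\delta\omega^{-2})\big),\qquad l=1,\dots,4,
\]
with $Lw_l$ negligible. We put $u_1=\sum_l(w_l+\overline{w_l})$.

\medskip
\noindent$\bullet$ \emph{Second order.} The amplitudes of the source lie in $\cS_0(\delta^2\lambda^2)$, and all its indices of type (b) are pure. Hence
\begin{equation}\label{u2}
u_2^0\in\cS_0(\delta^2\lambda^2),\qquad u_2^\alpha\in e_\alpha\cS_0(\delta^2\lambda^2\ell_\alpha)\quad(\alpha\ne0).
\end{equation}
Up to amplitudes in $\cS(\delta^2\lambda^2\omega^{-2})$, the sources $2Q_2(w_1,w_2)$ and $2Q_2(w_3,w_4)$ are equal to
\[
T_0=2\delta^2\lambda^2\chi_S^2\,q_\nu\,e^{i(\sigma t+\psi_0)},\qquad T_j=2\delta^2\lambda^2\chi_S^2\,\tilde q_j\,e^{i(-\sigma t+\psi_j+\vartheta_S)}.
\]
Write $H_0=u_2^{(1,1,0,0)}$ and $H_j=u_2^{(0,0,1,1)}$. To the same accuracy, $i\sigma H_0=T_0$ and $-i\sigma H_j=T_j$.

\medskip
\noindent$\bullet$ \emph{Third order.} The source has amplitudes in $\cS_0$. Its indices have odd sum, so they are of type (a) or (b), and Lemma \ref{l-WKB} applies. Indices with $\sum|\alpha_l|=1$ are pure, so the corresponding amplitudes of $u_3$ are in $\cS_0$.

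Four components are needed more precisely. Consider the indices $(1,0,1,1)$ and $(0,1,1,1)$. Let $w=w_1$, with the upper sign, for the first, and $w=w_2$, with the lower sign, for the second. The source is $2Q_2(H_j,w)$ plus terms of size $\delta^3\lambda^2$, because the other second-order components involved are of type (a). Thus it equals
\begin{equation}\label{src3}
\lambda^2H_j(N_0,N_0)\,w
\end{equation}
up to an amplitude in $\cS(\delta^3\lambda^3\omega^{-2})$. Define the scalar functions
\[
f=\tfrac12N_0^{-1}\big(H_j(N_0,N_0)\big)\in e^{-i\sigma t}\cS(\delta^2\lambda^2/\sigma),\qquad\varrho=-\tfrac{i\sigma}2N_0^{-1}f\in e^{-i\sigma t}\cS(\delta^2\lambda^2),
\]
and $f_\pm=\pm i\lambda f+\varrho$. Up to an amplitude in $\cS(\delta^3\lambda^3\omega^{-2})$ and a negligible term, Leibniz's rule gives
\[
L(f_\pm w)=(-i\sigma f_\pm\mp2i\lambda N_0f_\pm)\,w=(2\lambda^2N_0f-i\sigma\varrho)\,w.
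\]
The first term on the right is \eqref{src3}, and the second has size $\delta^3\lambda^2\sigma=\delta^3\lambda^3\omega^{-2}$. Correcting the error with Lemma \ref{l-WKB}, we may therefore take
\begin{equation}\label{u3}
u_3^{(1,0,1,1)}=f_+w_1,\qquad u_3^{(0,1,1,1)}=f_-w_2,\qquad\text{up to amplitudes in }\cS(\delta^3\lambda^2\omega^{-2}).
\end{equation}
Moreover,
\begin{equation}\label{rho}
\varrho-\tfrac14N_0^{-2}\big(T_j(N_0,N_0)\big)\in e^{-i\sigma t}\cS(\delta^2\lambda^2\omega^{-2}).
\end{equation}
The indices $(1,1,1,0)$ and $(1,1,0,1)$ are treated in the same way, exchanging $0$ with $j$ and $\sigma$ with $-\sigma$.

\medskip
\noindent$\bullet$ \emph{Fourth order.} The part of the source of index $0$ involves only $u_1$, $u_2$, and the components of $u_3$ with $\sum|\alpha_l|=1$. It is therefore in $\cS_0$, and Lemma \ref{l-WKB}(ii) applies. Lemma \ref{l-WKB}(i) removes all other indices except $\pm\mathbf1$.

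We now compute the part of index $\mathbf1$. Each of its terms is built from $w_1,w_2,w_3,w_4$, each used once. By \eqref{u2}, the terms coming from $Q_3$ and $Q_4$ are $O(\delta^4\lambda^4/\sigma)$. Since $H_0$ and $H_j$ have no phase of size $\lambda$, we have $Q_2(H_0,H_j)=O(\delta^4\lambda^4\omega^2/\sigma^2)$. The other terms of $Q_2(u_2,u_2)$ are $O(\delta^4\lambda^2)$. All of these are $O(\delta^4\lambda^4\omega^{-2})$.

There remains $2Q_2(u_1,u_3)$. Up to $O(\delta^4\lambda^4\omega^{-2})$, the components \eqref{u3} contribute
\[
2Q_2(f_+w_1,w_2)+2Q_2(w_1,f_-w_2).
\]
The terms in which an $x$-derivative falls on $f_\pm$ are $O(\delta^4\lambda^4\omega/\sigma)$. In the others, the large contributions $\pm i\lambda f$ cancel exactly, and we are left with $4\varrho\,Q_2(w_1,w_2)$. By \eqref{rho} and \eqref{split}, this equals, to the same accuracy,
\[
\tfrac12T_0N_0^{-2}\big(T_j(N_0,N_0)\big)=2\delta^4\lambda^4\chi_S^4\,q_\nu N_0^{-2}\big(c_je^{i(k\cdot y_j+\vartheta_S)}\big).
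\]
The two other components of $u_3$ give the last term of \eqref{K}. Adding the complex conjugate, we find that the part of the source which we have not removed is
\[
-\chi_S^4Y_S+O(\delta^4\lambda^4\omega^{-2}),\qquad\text{where}\quad\delta^4\lambda^4\omega^{-2}=J\tau^{p-1}\omega^{-2}\le\tau^{p+\kappa}.
\]

\medskip
To conclude, note that the amplitudes of $u_l$, and those of the sources in \eqref{hier}, have size $\delta^l$ times a fixed power of $\lambda$. Each derivative costs at most $\lambda$. This gives the bounds on the $u_l$, and the bound $C\tau^{p-C_3}$ in $C^{s-1}$ for the terms of index $\pm\mathbf1$, with $C_3$ independent of $p$. What remains in \eqref{Taylor} consists of $P(\bar g)$, of negligible terms, and of terms of order at least five in $\delta$. In $C^{s-1}$, these are $O(\tau^{5p/4-C'})$ with $C'$ independent of $p$, hence $O(\tau^{p+\kappa})$ for large $p$.
\end{proof}

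\subsection{Conclusion}

We can now check {\bf (H.2)}. Let $F$ satisfy \eqref{F}, and let $Z^1,Z^2$ be given by Lemma \ref{l-K}. Their components are compactly supported functions of $y_j\in(-\pi,\pi)^n$. On the rays which meet $B_2$, we thus have
\[
Z^j=\sum_\nu\sum_{k\in\mathbb Z^n}\mathrm{Re}\big(z_{j\nu k}(t)e^{ik\cdot y_j}\big)q_\nu,\qquad|z_{j\nu k}|+|\partial_tz_{j\nu k}|\le C\tau^p\langle k\rangle^{-n-1}\quad\text{on }I_\tau.
\]
Fix a cell $I\subset I_\tau$ with left endpoint $t_I$. For each label, write $-z_{j\nu k}(t_I)/(8\tau^{p-1})=a+ia'$ with $a,a'$ real. Both are $O(\tau)$. For small $\tau_0$, we may therefore give the four slots with this label the phases
\[
\vartheta_S=\pm\arccos a,\qquad\vartheta_S=\tfrac\pi2\pm\arccos a'.
\]
These depend continuously on $F$, and the four numbers $e^{i\vartheta_S}$ add up to $2(a+ia')$. By \eqref{param} and \eqref{Y}, on $I\times B_2$,
\begin{equation}\label{mean}
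\frac1J\sum_{S\subset I}Y_S=\sum_{j,\nu}\sum_{|k|_\infty\le\mu}\cK_j\Big(\mathrm{Re}\big(z_{j\nu k}(t_I)e^{ik\cdot y_j}\big)q_\nu\Big)=F+O(\tau^p/\mu).
\end{equation}

It remains to replace $\sum\chi_S^4Y_S$ by this average. Choose $b_I\in C_c^\infty(I)$, non-negative and of mean one, which is constant outside the two end slots and has $l$-th derivative $O(\omega^l)$. Then $\int_I|b_I-1|^2\le C|I|/J$. For $S\subset I$, set
\[
\Theta_S(t)=\int_{-\infty}^t\big(\chi_S^4-b_I/J\big).
\]
This function is supported in $I$ and is $O(1/\omega)$. With $u$ from Proposition \ref{p-waves}, we define
\[
U=u-\sum_S\Theta_SY_S.
\]
The added term is bounded in $C^{s+1}$ by $C\delta^4\tau^{-C'}$, with $C'$ independent of $p$. So the first two bounds of \eqref{H2} hold for large $p$, with $C_1$ independent of $p$. The nonlinear terms involving the correction are of order at least five in $\delta$. For the linear term, we have $L(\Theta_SY_S)=(\chi_S^4-b_I/J)Y_S+\Theta_SLY_S$, and
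\[
\sum_{S\subset I}|\Theta_SLY_S|\le CJ\omega^{-1}\mu^2\delta^4\lambda^4\le C\tau^p/\mu.
\]
By Proposition \ref{p-waves} and \eqref{mean}, it follows that $P(\bar g+U)=b_IF+O(\tau^{p+\kappa})$ on $I\times B_2$. Since $J^{-1/2}\le1/\mu=\tau^\kappa$, this gives the third bound of \eqref{H2}.

Thus {\bf (H.2)} holds, and Theorem \ref{t-local} follows from Theorem \ref{t-abstract}. \qed

\section{Non-existence on closed Lorentzian manifolds}\label{s-closed}

In this section we prove Theorem \ref{t-closed}. Norms and integrals refer to the Riemannian metric $\gamma=dz^2+g_\Sigma$, and $\|\cdot\|$ is the $L^2$ norm. The Levi-Civita connection $D$ of $\gamma$ is also that of $g_*$.

For small $c_0>0$, the tensor $\Ric(g_*)+c_0g_*$ is negative definite. We can therefore choose $c_1>0$ and $\cU$ so that every $g\in\cU$ satisfies
\begin{equation}\label{sign}
\Ric^{ab}+c_0g^{ab}\le-c_1\gamma^{ab},\qquad g^{-1}(dz,dz)\le-\tfrac12,
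\end{equation}
where the indices of $\Ric$ are raised with $g$. By shrinking $\cU$, we can make $|Dg|$ as small as we wish without changing $c_1$.

\subsection{A convexity bound for the difference of two flows}

Let $g,\tilde g$ be two Ricci flows on $[0,T]$, $T\le1$, with values in $\cU$ and $C^5$ norms at most $M$. Following \cite{Kot}, put
\[
X=(\Rm-\widetilde{\Rm},\ \nabla\Rm-\widetilde\nabla\widetilde{\Rm}),\qquad Y=\big(g-\tilde g,\ \Gamma-\tilde\Gamma,\ D(\Gamma-\tilde\Gamma)\big).
\]
With $\Box=g^{ab}\nabla_a\nabla_b$, and $*$ denoting contractions with the metric, the identities
\[
(\partial_t-\Box)\Rm=\Rm*\Rm,\qquad(\partial_t-\Box)\nabla\Rm=\Rm*\nabla\Rm,\qquad\partial_t\Gamma=g^{-1}*\nabla\Ric
\]
hold in every signature. We subtract the corresponding identities for $\tilde g$. The coefficients of $\Box-\widetilde\Box$ are $O(|Y|)$, and so is $D(g-\tilde g)$. Hence
\[
|(\partial_t-\Box)X|\le C(|X|+|Y|),\qquad|\partial_tY|\le C(|DX|+|X|+|Y|).
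\]
The operator $\Box$ differs from the symmetric operator $A=D_ag^{ab}D_b$ by first-order terms with coefficients $O(|Dg|)$, and by bounded terms of order zero.

Let $Z=(X,\epsilon_MY,r)$, where the last component is a constant $r>0$, taken in a fixed bounded range, and let $\cA=A\oplus0\oplus0$. We choose $\cU$ small independently of $M$, and then $\epsilon_M>0$ small. This gives
\begin{equation}\label{Z}
\partial_tZ=\cA Z+f,\qquad\|f\|^2\le2c_1\|DX\|^2+C\|Z\|^2.
\end{equation}
Define
\[
E=\|Z\|^2=\|X\|^2+\epsilon_M^2\|Y\|^2+r^2,\qquad\Lambda=\frac{(\cA Z,Z)}E=-\frac1E\int g^{ab}D_aX\cdot D_bX,\qquad\varpi=\frac{\|DX\|}{\sqrt E}.
\]
Fix a constant $K$, uniform over such pairs of flows, such that $\log(K/E)\ge1$.

\begin{proposition}\label{p-convex}
There is $C=C(M,T)$ such that
\begin{equation}\label{freq}
\Lambda(t)\le C\log\frac K{E(t)},\qquad0\le t\le T/2.
\end{equation}
\end{proposition}

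\begin{proof}
Differentiating $\Lambda$ with the help of \eqref{Z}, we find
\[
\Lambda'=\frac{(\cA'Z,Z)}E+\frac2{E^2}\Big(\|\cA Z+\tfrac f2\|^2E-(\cA Z+\tfrac f2,Z)^2\Big)-\frac{\|f\|^2}{2E}+\frac{(f,Z)^2}{2E^2}.
\]
The second and fourth terms are non-negative. Since $\partial_tg^{ab}=2\Ric^{ab}$, \eqref{sign} gives
\[
(\cA'Z,Z)\ge-2c_0(\cA Z,Z)+2c_1\|DX\|^2.
\]
Hence $\Lambda'\ge-2c_0\Lambda+c_1\varpi^2-C$. For $t\ge t_0$ and some $c_2>0$, we deduce the first of the inequalities
\begin{equation}\label{two}
\Lambda(t)\ge e^{-2c_0(t-t_0)}\Lambda(t_0)+c_2\int_{t_0}^t\varpi^2-C,\qquad|(\log E)'-2\Lambda|\le C(\varpi+1);
\end{equation}
the second follows directly from \eqref{Z}.

Let $t_0\le T/2$. We may assume that $\Lambda(t_0)>0$. Then \eqref{two} yields, with $c_3=c_3(T)>0$,
\[
\int_{t_0}^T\log\frac{E(t)}{E(t_0)}\,dt=\int_{t_0}^T(T-t)(\log E)'\,dt\ge c_3\Lambda(t_0)+\int_{t_0}^T\big(c_2(T-t)^2\varpi^2-C(T-t)\varpi\big)\,dt-C.
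\]
The last integrand is bounded below, and the left-hand side is at most $T\log(K/E(t_0))$.
\end{proof}

\subsection{Unstable perturbations of high frequency}

The following lemma shows that timelike oscillations violate \eqref{freq}, even when they are exponentially small.

\begin{lemma}\label{l-unstable}
Let $g_0\in\cU\cap C^\infty$ and $\tilde g_0=g_0+e^{-\lambda}\cos(\lambda z)\,g_\Sigma$, with $\lambda\in\mathbb N$. Form $X,Y,E,\Lambda$ from this pair, with $r^2=\|X\|^2+\epsilon_M^2\|Y\|^2$. Then, for some $c>0$ and all large $\lambda$,
\[
\Lambda\ge c\lambda^2,\qquad E\ge e^{-2\lambda}.
\]
\end{lemma}

\begin{proof}
Expanding in $\lambda$, we have $Y=O(e^{-\lambda}\lambda^2)$ and
\[
X=e^{-\lambda}\big(\lambda^3\sin(\lambda z)X_0+O(\lambda^2)\big),\qquad DX=e^{-\lambda}\big(\lambda^4\cos(\lambda z)\,dz\otimes X_0+O(\lambda^3)\big).
\]
The first component of $X_0$ is zero. The second is a non-zero multiple of the tensor product of $dz$ with the Kulkarni--Nomizu product of $dz^2$ and $g_\Sigma$, so it vanishes nowhere. Thus $E$ is comparable to $e^{-2\lambda}\lambda^6$. By the second inequality in \eqref{sign}, $(\cA Z,Z)\ge ce^{-2\lambda}\lambda^8$.
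\end{proof}

\subsection{Conclusion}

For $M\in\mathbb N$, let $\mathcal F_M$ be the set of $g_0\in\cU\cap C^\infty$ which have a Ricci flow on $[0,1/M]$, with values in $\cU$ and $C^5$ norm at most $M$. Every smooth metric in $\cU$ which has a $C^5$ flow belongs to some $\mathcal F_M$.

Any two distinct elements of $\mathcal F_M$ satisfy \eqref{freq} at $t=0$, with $r$ chosen as in Lemma \ref{l-unstable}. This inequality involves only the initial metrics, and both sides are continuous in the $C^\infty$ topology. It therefore holds for any two distinct elements of the closure of $\mathcal F_M$ in $\cU\cap C^\infty$.

Suppose that $g_0$ is an interior point of this closure. The metrics $\tilde g_0$ of Lemma \ref{l-unstable} tend to $g_0$ in $C^\infty$, so they belong to the closure for large $\lambda$. This gives $c\lambda^2\le C(2\lambda+\log K)$, which is impossible. Hence each $\mathcal F_M$ is nowhere dense, and the first assertion of Theorem \ref{t-closed} follows from Baire's theorem.

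For the second assertion, let $g(0)=\tilde g(0)$, and take $T$ so small that both flows stay in $\cU$. Then $E(0)=r^2$ and $\Lambda(0)=0$. Put $u=\log(K/E)\ge1$. By \eqref{freq} and \eqref{two}, for $t\le T/2$,
\[
u'\ge-Cu-C\varpi,\qquad\int_0^t\varpi^2\le Cu(t).
\]
Integrating, we obtain $u(0)\le Cu(t)$, with $C$ independent of $r$. As $r\to0$, we have $u(0)\to\infty$, and hence $E(t)\to0$. Thus $g(t)=\tilde g(t)$ for $t\le T/2$. \qed

\end{document}
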